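\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Res}{Res}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\Ht}{\mathsf H}
\newcommand{\pp}{\mathsf p}
\newcommand{\cO}{\mathcal O}
\newcommand{\bG}{\mathbf G}
\newcommand{\tG}{\widetilde{\mathbf G}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
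\newcommand{\fu}{\mathfrak u}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Density for congruence subgroups of bounded degree]{Sarnak's density hypothesis for congruence subgroups of bounded degree in $\SL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be $\SL_n(\Z)$ or a cocompact lattice in $\SL_n(\R)$ coming from a division algebra over $\Q$. We prove the Sarnak--Xue counting conjecture, in the general form proposed by Golubev--Kamber, for all subgroups of $\Gamma$ defined by polynomial congruences of bounded degree. The congruences and their moduli are otherwise arbitrary. We deduce the spherical density hypothesis, and the Sarnak--Xue multiplicity bound for every irreducible unitary representation, for the cuspidal spectrum of these subgroups. When the level is supported on a fixed finite set of primes, the spectral bounds hold for every congruence subgroup.
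\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main results}
Fix $n\ge2$ and let $G:=\SL_n(\R)$. Let $\mathcal A$ be either $\Mat_n(\Q)$ or a central division algebra of degree $n$ over $\Q$ which splits over $\R$. Let $\mathcal R\subset\mathcal A$ be a maximal order, equal to $\Mat_n(\Z)$ in the first case, and let $\Gamma<G$ be its group of elements of reduced norm $1$. Thus $\Gamma$ is $\SL_n(\Z)$ or a cocompact lattice. Using Euclidean operator norms, define
\[
\Ht(g):=\prod_{i=1}^{n-1}\|{\wedge}^i g\|\qquad\text{for all }g\in G.
\]
The set $\{\Ht\le X\}$ has volume $X^{2+o(1)}$. For a subgroup $\Gamma'<\Gamma$ of finite index, let $\fix(\gamma)$ be the number of fixed points of $\gamma\in\Gamma$ on $\Gamma/\Gamma'$, and define
\[
\mathcal N_{\Gamma'}(X):=\sum_{\gamma\in\Gamma,\ \Ht(\gamma)\le X}\fix(\gamma).
\]

\begin{definition}[Degree]
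A subgroup $\Gamma'<\Gamma$ has \emph{degree at most $D$} if it is the set of solutions in $\Gamma$ of finitely many congruences $P_i(\gamma)\equiv0\pmod{q_i}$, where the $P_i$ are integral polynomials of degree at most $D$ in the coordinates of $\mathcal R$.
\end{definition}

The moduli and the number of congruences are not restricted. In $\SL_n(\Z)$, degree $1$ already includes the stabilizer of any collection of vectors and submodules of $(\Z/q\Z)^n$, for any $q$. In particular it includes the congruence subgroups of every parabolic type. Stabilizers of bilinear forms modulo $q$ have degree at most $2$. A bound on the degree is preserved by finite intersections.

\begin{theorem}\label{thm:count}
Let $\Gamma'<\Gamma$ have index $V$ and degree at most $D$. Then, for all $X\ge1$ and $\epsilon>0$, we have
\[
\mathcal N_{\Gamma'}(X)\ll_{\Gamma,D,\epsilon}(XV)^\epsilon\,(X^2+VX).
\]
\end{theorem}

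\begin{remark}
In the range $X\le V$ this is the \emph{weak injective radius property}, which Golubev--Kamber conjecture for all sequences of congruence subgroups \cite[\S2]{GK}. For principal congruence subgroups it is the lattice point bound predicted by Sarnak--Xue \cite{SX}.
\end{remark}

We turn to the spectral consequences. For an irreducible unitary representation $\pi$ of $G$, let $\pp(\pi)\in[2,\infty]$ be the infimum of the $\pp\ge2$ such that the $\SO(n)$-finite matrix coefficients of $\pi$ lie in $L^\pp(G)$. Let $m(\pi,\Gamma')$ be the multiplicity of $\pi$ in $L^2_{\rm cusp}(\Gamma'\backslash G)$, which is all of $L^2(\Gamma'\backslash G)$ when $\Gamma$ is cocompact. If $\pi$ is spherical, let $\lambda_\pi$ be its spectral parameter.

\begin{theorem}\label{thm:density}
Let $\Gamma'<\Gamma$ have index $V$ and degree at most $D$, and let $\epsilon>0$.
\begin{enumerate}
\item For every irreducible unitary representation $\pi$ of $G$, we have
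\[
m(\pi,\Gamma')\ll_{\Gamma,D,\pi,\epsilon}V^{2/\pp(\pi)+\epsilon}.
\]
\item There is $A=A(n)$ such that for all $\pp\ge2$ and $T\ge1$, we have
\[
\sum_{\pi\ {\rm spherical},\ \|\lambda_\pi\|\le T,\ \pp(\pi)\ge\pp}m(\pi,\Gamma')\ll_{\Gamma,D,\epsilon}T^AV^{2/\pp+\epsilon}.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:all}
Let $\Gamma'<\Gamma$ be any congruence subgroup, of index $V$ and level $q$, and let $\rad(q)$ be the product of the primes dividing $q$. Both bounds of Theorem~\ref{thm:density} hold with $V\rad(q)^{n^2-1}$ in place of $V$, with constants independent of the degree. In particular, they hold as stated along every sequence of congruence subgroups with $\log\rad(q)=o(\log q)$.
\end{corollary}

\begin{remark}
We fall short of the full conjecture of \cite{GK} for these lattices in two respects. First, our constants depend on $D$. So we do not cover, for example, all the groups between $\Gamma_1(p)$ and $\Gamma_0(p)$ as the prime $p$ varies. Second, we do not prove that the constant in Theorem~\ref{thm:density}(1) is locally uniform in nonspherical $\pi$.
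\end{remark}

\subsection{Historical background}
Sarnak--Xue \cite{SX} proposed the exponent $2/\pp(\pi)$ as a substitute for the Ramanujan conjecture. They proved it, by counting lattice points, for principal congruence subgroups of cocompact arithmetic lattices in $\SL_2(\R)$ and $\SL_2(\C)$. For products of these two groups, see also \cite{FHMM}. Golubev--Kamber \cite{GK} formulated the counting and density conjectures for general congruence subgroups. They showed that the counting bound implies the multiplicity bound for cocompact lattices and, given a spectral gap, optimal lifting. Lutsko \cite{Lut} derives spherical density for cocompact towers from a counting hypothesis.

For $\SL_n(\Z)$ with $n\ge3$, the conjectures have been established one family at a time. Blomer--Buttcane--Maga \cite{BBM} and Blomer \cite{Blo} treated the groups $\Gamma_0(q)$, and Assing \cite{Ass} treated groups of Borel type. Principal congruence subgroups were treated by Assing--Blomer \cite{AB}, with a complement by Jana--Kamber \cite{JK}. Assing--Blomer--Nelson \cite{ABN} extended this to all levels and transferred it to certain cocompact lattices. These density theorems rest on the Kuznetsov formula. Some of them have exponents better than $2/\pp$, which we do not recover. Kamber--Lavner \cite{KL} proved the counting bound for the actions of $\SL_3(\Z)$ on points and on flags over $\F_p$. For general congruence subgroups in higher rank, the best results known to us are the small power savings of \cite{ABB} and \cite{FL}.

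Our starting point is a different counting problem. Eskin--Mozes--Shah \cite{EMS}, following \cite{DRS,EM}, found the asymptotic number of integral matrices with a fixed irreducible characteristic polynomial. Sarkar \cite{Sar} obtained a power saving for totally real cubic polynomials, and Luo--Song--Zeng \cite{LSZ} obtained the asymptotic for an arbitrary fixed polynomial. Upper bounds which are uniform in the polynomial are studied in \cite{BGS,Hab}. We prove a uniform upper bound which also records a congruence condition, and then sum it over all polynomials.

\subsection{Outline of the proof of Theorem~\ref{thm:count}}
The unfolding argument of \cite{DRS,EM,EMS} expresses the count in one conjugacy class through translates of an orbit of the centralizer. An asymptotic formula requires these translates to equidistribute, but an upper bound only requires their mass. In the adelic form of Borovoi--Rudnick \cite{BR}, this shows that a class contributes at most about $VX\prod_pw_p$ to $\mathcal N_{\Gamma'}(X)$. Here $w_p$ is the volume of the part of the class inside the $p$-adic closure of $\Gamma'$. So we must prove
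\begin{equation}\label{eq:goal}
\sum_{\rm classes}\ \prod_pw_p\ll (XV)^\epsilon(1+X/V).
\end{equation}
For regular classes, the sum runs over the coefficients $c$ of the characteristic polynomial in boxes of volume $X$, and $\prod_pw_p$ has mean value about $1/V$. The difficulty is that the sides of a box can be much shorter than the level, and that we have no formula for $w_p$. In the case of \cite{SX} this step is the congruence $\operatorname{tr}\gamma\equiv2\pmod{q^2}$.

We do not classify subgroups. We parametrize matrices by an invariant flag together with a triangular matrix, and cut the parameter space into cells over $\overline\Q_p$. At a generic point of a cell, its widths are measured by derivations. Differentiating the flag gives linear inequalities between these widths and the elementary divisors of the Lie lattice of $\Gamma'$. An inequality for Vandermonde matrices, Lemma~\ref{lem:vdm}, turns them into a bound in which the $j$th coefficient is charged the fraction $\frac{j+1}{n(n-1)}$ of $\log V$. On the other hand, the $j$th shortest side of the box always has at least this fraction of its logarithmic volume. The two facts together give \eqref{eq:goal}. The same inequalities handle the singular classes.

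Several tools are borrowed. Lemma~\ref{lem:box} is a variant of the volume bounds for varieties of bounded degree in \cite{Ser}. The triangular system of minors in Lemma~\ref{lem:arch} appears in \cite{Knu}. The cell decomposition follows Denef \cite{Den}, and measuring volumes by bounded derivations is in the spirit of \cite{Tem}. The greedy ordering in Lemma~\ref{lem:vdm} is Bhargava's \cite{Bha}. Claims~1 and~2 in Section~\ref{sec:local} are analogues of the Oberlin condition studied in \cite{Gre}.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:class} bounds the count in one class. Section~\ref{sec:cells} constructs cells and their generic points, and Section~\ref{sec:local} proves the main local estimate. We prove Theorem~\ref{thm:count} in Section~\ref{sec:sum}, and the spectral results in Section~\ref{sec:spectral}.

\section{Notation and preliminaries}\label{sec:prelim}

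\subsection{Asymptotic notation}
Implied constants may depend on $\Gamma$, $D$ and $\epsilon$, and \emph{bounded} means $O(1)$. They never depend on $\Gamma'$, on a conjugacy class, or on a prime. The letter $A$ denotes a bounded exponent which may change from line to line. When a prime $p$ is fixed, $a\lesssim b$ means $p^a\ll p^b$.

The level $q$ of $\Gamma'$ is the least integer with $\Gamma(q)\subset\Gamma'$. It satisfies $q\ll V^A$ \cite[\S6.1]{LS}.

\subsection{Valued fields and definable sets}
Let $\K:=\overline\Q_p$, with $\val(p)=1$ and $|x|=p^{-\val(x)}$. A \emph{valued field} is an extension $L$ of $\K$ with an extension $\val:L^\times\to\Q$. Its valuation ring is $O_L$. As a scalar, $p^h$ denotes any element of $\K$ of valuation $h\in\Q$. Derivations of $L$ are $\K$-linear. A derivation $\partial$ is \emph{contracting} if $|\partial x|\le|x|$ for all $x\in L$.

A \emph{lattice} in a finite-dimensional $L$-vector space is a finitely generated $O_L$-submodule which spans it. Given a reference basis, $\cov$ denotes the valuation of the determinant of a basis of the lattice. It is additive in exact sequences, and it decreases when the lattice grows. In spaces of matrices we use the reference vectors $E_{ab}$ for $a\ne b$ and $E_{aa}-E_{a+1,a+1}$.

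A subset of $\K^M$ is \emph{definable} if it is given by a first-order formula \emph{of bounded length} in the language of valued fields, with parameters in an extension of $\Q_p$ of bounded degree. Algebraically closed, nontrivially valued fields admit elimination of quantifiers \cite{Rob}. Hence a definable set is a Boolean combination of boundedly many conditions $|P|\le|Q|$, where $P$ and $Q$ are polynomials of bounded degree over the field of the parameters. The same description is valid over every algebraically closed valued field. By the compactness theorem, a nonempty definable set has a point of bounded degree over $\Q_p$. All these bounds are independent of $p$.

\subsection{Congruence subgroups and their Lie lattices}
Let $\tG:=\mathcal A^\times$ and $\bG:=\SL_1(\mathcal A)$, as $\Q$-groups. Let $\widetilde K_p:=\mathcal R_p^\times$ and $K_p:=\widetilde K_p\cap\bG(\Q_p)$. We identify $\mathcal A\otimes\K$ with $\Mat_n(\K)$, over an extension of $\Q_p$ of degree at most $n$, so that $\mathcal R\subset\Mat_n(O_\K)$.

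Let $\Gamma'$ have degree at most $D$. Let $\mathcal P$ be the space of functions on $\bG$ given by rational polynomials of degree at most $D$, on which $\bG$ acts by right translation. Since $\Gamma'$ is Zariski dense,
\[
\Lambda:=\{P\in\mathcal P:P(\Gamma')\subset\Z\}
\]
is a $\Z$-lattice. It is stable under $\Gamma'$ and contains the $P_i/q_i$, so its stabilizer in $\Gamma$ is exactly $\Gamma'$. Embed $\bG$ in $\GL(\mathcal A\oplus\mathcal P)$, put $\mathcal L:=\mathcal R\oplus\Lambda$, and define
\begin{gather*}
K_p':=\bG(\Q_p)\cap\GL(\mathcal L_p),\qquad \mathcal H(L):=\bG(L)\cap\GL(\mathcal L\otimes O_L),\\
\fh_p:=\operatorname{Lie}(\bG)(\Q_p)\cap\End(\mathcal L_p),\qquad \fh_L:=\fh_p\otimes O_L\subset\mathfrak{sl}_n(O_L).
\end{gather*}
Then $\mathcal H(\K)\subset\SL_n(O_\K)$ is definable. Write $[K_p:K_p']=p^{v_p}$ with $v_p\in\R$. By strong approximation, $V=\prod_{p\mid q}p^{v_p}$. The divisor bound shows that a product over $p\mid q$ of factors $O((1+v_p)^A)$ is $O(V^\epsilon)$.

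\begin{lemma}\label{lem:lie}
If $g\in\mathcal H(L)$ and $\partial$ is contracting, then $g^{-1}\partial g\in\fh_L$. Moreover, $\cov(\fh_L)\gtrsim v_p$.
\end{lemma}

\begin{proof}
In a basis of $\mathcal L$, the matrix $g^{-1}\partial g$ is integral and lies in the Lie algebra. Since $\fh_p$ is a direct summand of $\End(\mathcal L_p)$, the first assertion follows.

Let $\mathfrak g_p$ be the trace zero part of $\mathcal R_p$. It suffices to show $[K_p:K_p']\ll[\mathfrak g_p:\fh_p]$. For bounded $p$ this follows from $\exp(p^2\fh_p)\subset K_p'$. For large $p$, the kernel of $K_p'\to\GL(\mathcal L/p)$ is $\exp(p\fh_p)$, so we must show that the image has $\gg p^{n^2-1}$ elements.

The flat closure of $\bG$ in $\GL(\mathcal L_p)$ has as special fiber a group scheme of dimension $n^2-1$. This fiber therefore has at least $(p-1)^{n^2-1}$ points over $\F_p$. By flatness each of them lifts to $\mathcal H(\K)$. Its lifts form a definable set, so there is one over a Galois extension $E/\Q_p$ of bounded degree. The lifts over $E$ form a torsor under a pro-$p$ group. If $p>[E:\Q_p]$, the Galois group has a fixed point on this torsor, and this point lies in $K_p'$.
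\end{proof}

\subsection{Conjugacy classes and their volume forms}\label{sub:classes}
A \emph{class} is a conjugacy class $\cO\subset\bG$ over $\overline\Q$ whose invariant factors $\phi_1,\phi_2,\dots$, with $\phi_{\ell+1}\mid\phi_\ell$, have integral coefficients. Every element of $\Gamma$ lies in a class. Put $f_\ell:=\phi_\ell/\phi_{\ell+1}$. These are monic integral polynomials with $f_\ell(0)=\pm1$. They determine $\cO$, and its characteristic polynomial is $\prod_\ell f_\ell^\ell$.

To each root of $f_\ell$, counted with multiplicity, attach a scalar \emph{block} of size $\ell$. Order the blocks so that those of $f_1$ come first. Let $t=\operatorname{diag}(t_1,\dots,t_n)$ be the resulting matrix. Let $P<\GL_n$ be the block upper triangular group, $N$ its unipotent radical, and $\bar N$ the opposite group, with Lie algebras $\fn$ and $\bar\fn$. For any order of the blocks, the conjugation map $\GL_n\times^PtN\to\overline\cO$ is onto, and is an isomorphism over $\cO$ \cite{Kra}. So $\cO$ has charts
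\begin{equation}\label{eq:chart}
g=x\,tu\,x^{-1},\qquad x=\sigma\bar u,\qquad \bar u\in\bar N,\quad u\in N,
\end{equation}
indexed by permutation matrices $\sigma$. It carries the invariant form
\[
\omega:=\prod_{E_{ab}\in\fn}(t_a/t_b)^{1/2}\,d\bar u\,du,
\]
which is defined up to sign. As $\GL_n/P$ is projective, every complex point lies in a chart in which $\bar u$ is bounded. Likewise, every point of $\cO\cap\SL_n(O_\K)$ lies in a chart in which $\bar u$ and $u$ are integral. The $t_a$ are algebraic units, so $|\omega|_p=|d\bar u\,du|_p$.

The form $\omega^{\otimes2}$ does not depend on the order of the blocks. Indeed, suppose first that distinct blocks have distinct eigenvalues. Substituting $tu=u'tu'^{-1}$ shows that $\omega$ is the standard invariant form on the quotient of $\GL_n$ by the centralizer of $t$, times $\pm\prod_{E_{ab}\in\fn}\bigl((t_a/t_b)^{1/2}-(t_b/t_a)^{1/2}\bigr)$. The general case follows by continuity, since for fixed block sizes the pairs $(t,g)$ form a smooth irreducible variety. It follows that $\omega^{\otimes2}$ is defined over $\Q$. By the product formula, $\omega$ may thus be used in place of a rational form in adelic measures. We define
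\[
w_p(\cO):=|\omega|_p(\cO\cap K_p').
\]

\section{Uniform count of integral points in a conjugacy class}\label{sec:class}

Let $\mathcal F_Y\subset\Gamma\backslash G$ be the image of $\{x\in G:\|x\|\le Y\}$. The goal of this section is the following bound.

\begin{proposition}\label{pro:class}
For every class $\cO$ and all $X,Y\ge2$, we have
\[
\int_{\mathcal F_Y}\ \sum_{\gamma\in\Gamma\cap\cO,\ \Ht(x^{-1}\gamma x)\le X}\fix(\gamma)\,dx\ll(XYV)^\epsilon\,VX\prod_{p\mid q}w_p(\cO).
\]
\end{proposition}

The coordinates in \eqref{eq:chart} are defined only over an extension of the local field. The next lemma lets us integrate in them nevertheless.

\begin{lemma}\label{lem:box}
Let $k$ be $\R$ or $\Q_p$, and let $E/k$ have bounded degree. Let $Z$ be a smooth $k$-variety of dimension $d$ and $y_1,\dots,y_d$ regular functions on $Z$ over $E$, all described by boundedly many polynomials of bounded degree. Then
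\[
\int_{\{z\in Z(k):\,|y_i(z)|\le B_i\text{ for all }i\}}|dy_1\wedge\dots\wedge dy_d|\ll B_1\cdots B_d.
\]
\end{lemma}

\begin{proof}
Choose a $k$-basis $(e_j)$ of $E$ with $\max_j|a_je_j|\le|\sum_ja_je_j|$ for all $a_j\in k$, and write $y_i=\sum_jy_{ij}e_j$. Expand the wedge product. By B\'ezout's theorem, each map $(y_{1j_1},\dots,y_{dj_d}):Z(k)\to k^d$ has boundedly many nondegenerate preimages of any point. On the domain of integration it takes values in a box with sides $O(B_i/|e_{j_i}|)$. The change of variables formula gives the bound.
\end{proof}

\begin{lemma}\label{lem:arch}
For $X\ge2$, we have $|\omega|_\infty\{g\in\cO(\R):\Ht(g)\le X\}\ll X(\log X)^A$.
\end{lemma}

\begin{proof}
We work in a complex chart with $\bar u$ bounded, so that $\Ht(tu)\ll X$. Let $\varsigma$ be the permutation whose inversions are the positions of $\fn$, and let $(i_1,\dots,i_\nu)$ be a reduced word for it. Let $g_i(z)$ be the identity matrix with the block $\left(\begin{smallmatrix}z&1\\1&0\end{smallmatrix}\right)$ inserted in rows and columns $i,i+1$. The equation
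\[
u\varsigma=g_{i_1}(z_1)\cdots g_{i_\nu}(z_\nu)
\]
defines coordinates on $N$ with $du=\pm dz$.

Let $\Delta_i$ be the upper left $i\times i$ minor, and put $\psi_j:=\Delta_{i_j}(g_{i_1}(z_1)\cdots g_{i_j}(z_j))$. Let $j^-$ be the largest index less than $j$ with $i_{j^-}=i_j$. If there is none, we read $\psi_{j^-}$, and $\Psi_{j^-}$ below, as $1$. Right multiplication by $g_i(z)$ changes $\Delta_{i'}$ only by a sign for $i'\ne i$. It replaces $\Delta_i$ by $z\Delta_i$ plus another minor. Hence $\psi_j$ depends only on $z_1,\dots,z_j$, and $\partial\psi_j/\partial z_j=\pm\psi_{j^-}$.

Let $M\ll X^A$ be a power of $2$ bounding all $|z_j|$ and $|\psi_j|$. Let $\Psi_j$ be the least power of $2$ which is at least $\max(|\psi_j|,M^{j-\nu})$. There are $O((\log X)^A)$ possibilities for $(\Psi_j)$, and we fix one. If $j^-$ exists and $\Psi_{j^-}=M^{j^--\nu}$, put $y_j:=z_j$. Otherwise put $y_j:=\psi_j/\Psi_{j^-}$. In both cases
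\[
|y_j|\le\Psi_j/\Psi_{j^-}\qquad\text{and}\qquad|\partial y_j/\partial z_j|\ge1/2.
\]
We apply Lemma~\ref{lem:box} to the $y_j$ and the entries of $\bar u$. The product of the $\Psi_j/\Psi_{j^-}$ telescopes. So the measure of the piece is
\[
\ll\prod_{i=1}^{n-1}|t_1\cdots t_i|\max(1,|\Delta_i(u\varsigma)|),
\]
where $u$ is any of its points. The $i$th factor is at most $\|{\wedge}^i(tu)\|$, so the product is $O(X)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:class}]
We may assume that the left side is nonzero. Fix $\gamma\in\Gamma\cap\cO$. The set $\cO(\Q)$ is the $\tG(\Q)$-orbit of $\gamma$. Let $\mathbf Z<\tG$ be the centralizer of $\gamma$. Modulo its unipotent radical, $\mathbf Z$ is a product of multiplicative groups of central simple algebras over fields $F_i$, each generated by an eigenvalue of $\gamma$. Put $\zeta_\gamma:=\prod_i\zeta_{F_i}$. Let $\mathfrak d$ be the discriminant of the squarefree part of the characteristic polynomial, multiplied by the primes at which $\mathcal A$ ramifies. Then $0<|\mathfrak d|\ll X^A$, and $\prod_i\Res_{s=1}\zeta_{F_i}\ll X^\epsilon$.

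The Tamagawa number of $\mathbf Z$ is $1$ \cite[Chapters II, III]{Wei}. The quotient of the Tamagawa measures of $\tG$ and $\mathbf Z$ is
\begin{equation}\label{eq:tam}
\prod_i\Res_{s=1}\zeta_{F_i}\cdot|\omega|_\infty\prod_p\frac{\zeta_p(1)}{\zeta_{\gamma,p}(1)}|\omega|_p.
\end{equation}

\smallskip\noindent\emph{Step 1: unfolding.}
Let $K'=\prod K_p'$, $K=\prod K_p$ and $\widetilde K=\prod\widetilde K_p$. The group $K_p\Z_p^\times$ has bounded index in $\widetilde K_p$. So for $\gamma'\in\Gamma$ and probability Haar measures,
\[
\fix(\gamma')=V\int_K1_{K'}(k^{-1}\gamma'k)\,dk\ll V^{1+\epsilon}\int_{\widetilde K}1_{K'}(k^{-1}\gamma'k)\,dk.
\]
If $\|x\|\le Y$ and $\Ht(x^{-1}\gamma'x)\le X$, the coordinates of $\gamma'$ are $O((XY)^A)$. Hence there is $T$ with $q|\mathfrak d|\le T\ll(qXY)^A$ such that all these $\gamma'$ keep their Jordan type modulo every $p>T$. Let $\Phi$ be the indicator function of those $g\in\cO(\A)$ for which $\Ht(g_\infty)\le X$, the finite part lies in $K'$, and $g_p$ keeps its Jordan type modulo $p$ for all $p>T$.

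The space $\Gamma\backslash(G\times\widetilde K)$ embeds in $\tG(\Q)\R_{>0}\backslash\tG(\A)$. Let $\mathcal F$ be the image of the part above $\mathcal F_Y$. By unfolding, the left side of the proposition is
\begin{equation}\label{eq:unfold}
\ll V^{1+\epsilon}\int_{\mathbf Z(\A)\backslash\tG(\A)}\Phi(y^{-1}\gamma y)\,\operatorname{vol}\{z\in\mathbf Z(\Q)\R_{>0}\backslash\mathbf Z(\A):zy\in\mathcal F\}\,dy.
\end{equation}

\smallskip\noindent\emph{Step 2: the inner volume is $O((\log XY)^A)$ when $\Phi(y^{-1}\gamma y)\neq0$.}
If $\mathcal A$ is a division algebra, there is only one $F_i$ and the whole quotient has bounded volume. Let $\mathcal A=\Mat_n(\Q)$, and normalize $|\det z|=|\det y|=1$. Then $zy$ defines a $\gamma$-stable Euclidean lattice in $\Q^n$. If $zy\in\mathcal F$, this lattice has a basis in which $\gamma$, the Gram matrix and its inverse have entries $O((XY)^A)$.

Let $U=\ker f(\gamma)^j$ with $f$ irreducible. The covolume of the intersection of the lattice with $U$ therefore has logarithm $O(\log XY)$. As a function of $z$, this covolume is proportional to $|\det(z|_U)|^{-1}$. The characters $\det(z|_U)$ generate a subgroup of bounded index in the group of rational characters of $\mathbf Z$. So each of a basis of these characters has logarithmic modulus in an interval of length $O(\log XY)$. Since the Tamagawa number is $1$, the bound follows.

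\smallskip\noindent\emph{Step 3: the finite places.}
For every $p$, Lemma~\ref{lem:box} in the integral charts gives $|\omega|_p(\cO\cap K_p)\ll1$.

Now let $p\nmid q\mathfrak d$. The semisimple part $\gamma_s$ generates an \'etale $\Z_p$-algebra. Hence the semisimple part of every element of $\cO\cap K_p$ is $\widetilde K_p$-conjugate to $\gamma_s$. In the centralizer of $\gamma_s$ over $\Z_p$, let $\mathbf Q$ be the stabilizer of the flag of kernels of the powers of $\gamma-\gamma_s$, and let $\mathbf U$ be its unipotent radical. The $\Z_p$-points of the smooth scheme $\tG\times^{\mathbf Q}\gamma_s\mathbf U$ parametrize $\cO\cap K_p$ up to a null set. Over an unramified extension this scheme is $\GL_n\times^PtN$, for a suitable order of the blocks. So $\omega$ generates its top differential forms. Counting points modulo $p$ gives
\[
|\omega|_p(\cO\cap K_p)=p^{-\dim\cO}\,\frac{|\tG(\F_p)|\,|\mathbf U(\F_p)|}{|\mathbf Q(\F_p)|}=1+O(p^{-1}).
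\]
The points which keep their Jordan type reduce to a single $\tG(\F_p)$-orbit. By the formula for the order of a finite general linear group, their measure is
\[
\frac{\zeta_{\gamma,p}(1)}{\zeta_p(1)}\bigl(1+O(p^{-2})\bigr).
\]

Consequently, in the integral of $\Phi$ against \eqref{eq:tam}, the primes $p>T$ contribute $O(1)$. The primes $p\le T$ not dividing $q$ contribute $O(|\mathfrak d|^\epsilon(\log T)^A)$. Those dividing $q$ contribute $O(q^\epsilon)\prod_{p\mid q}w_p(\cO)$. Together with Lemma~\ref{lem:arch} and \eqref{eq:unfold}, this proves the proposition.
\end{proof}

\section{Cells and their generic points}\label{sec:cells}

In this section we cut a definable set into cells, and realize the widths of each cell by derivations.

\begin{lemma}\label{lem:der}
Let $\partial$ be a derivation of a valued field $L$ with $|\partial x|\ll|x|$. Its extension to a valued extension $L'/L$ of bounded degree also satisfies $|\partial x|\ll|x|$.
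\end{lemma}

\begin{proof}
We may complete both fields and assume that $L'/L$ is Galois. The inertia group is solvable, and $L$ contains all roots of unity. So it suffices to treat unramified extensions and Kummer extensions of prime degree $\ell$.

In the first case $O_{L'}=O_L[\vartheta]$, where the minimal polynomial of $\vartheta$ has unit derivative at $\vartheta$. Hence $|\partial\vartheta|\ll1$, and the bound follows. In the second case $L'=L(\vartheta)$ with $\vartheta^\ell\in L$, so $|\partial\vartheta|\ll|\vartheta|/|\ell|$. If $x=\sum_{i<\ell}x_i\vartheta^i$, averaging over the Galois group gives $|x_i\vartheta^i|\le|x|/|\ell|$. Therefore $|\partial x|\ll\ell^2|x|$.
\end{proof}

\begin{proposition}\label{pro:cells}
Let $\Omega\subset O_\K^M$ be definable, let $k\ge1$ be an integer, and fix a bound on degrees over $\Q_p$. The points of $\Omega$ of at most that degree are covered by $O(k^M)$ subsets $\Omega(\mathbf r)\subset\Omega$, indexed by vectors $\mathbf r\in(\Q\cap[0,k])^M$, with the following properties.
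\begin{enumerate}
\item For each $j$ there are boundedly many polynomials $P(z_1,\dots,z_j)$, of bounded degree and over a field of bounded degree, such that every $z\in\Omega(\mathbf r)$ satisfies $\val(z_j-\zeta)\ge r_j$ for a root $\zeta$ of some nonzero $P(z_1,\dots,z_{j-1},\cdot)$.
\item There are a valued field $L$, a point $z\in\Omega(L)$ and, for each $j$ with $r_j<k$, a derivation $\partial_j$ of $L$ such that
\[
|\partial_jx|\ll|x|\ \ (x\in L),\qquad \partial_jz_i=0\ \ (i<j),\qquad \val(\partial_jz_j)=r_j.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Given $\mathbf r$, we define $\Omega_j'\subset\Omega_j\subset O_\K^j$ by descending induction, starting from $\Omega_M:=\Omega$. Describe $\Omega_j$ without quantifiers. Call \emph{centers} the number $0$ and the roots in $z_j$ of those polynomials of the description which remain nonzero when $z_1,\dots,z_{j-1}$ are specialized. Let $\Omega_j'$ be the set of points of $\Omega_j$ with $\min(k,\val(z_j-\zeta))=r_j$, where $\zeta$ is a center nearest to $z_j$. Let $\Omega_{j-1}$ be the projection of $\Omega_j'$. Finally, put
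\[
\Omega(\mathbf r):=\{z:(z_1,\dots,z_j)\in\Omega_j'\text{ for all }j\}.
\]
A point of $\Omega$ determines $r_M,r_{M-1},\dots,r_1$ in turn. If it has bounded degree, so do the centers. Then the $r_j$ have bounded denominators, and all the sets above are definable. We keep only the vectors $\mathbf r$ which arise in this way. This gives the covering and property~(1).

We prove (2) by ascending induction. Suppose that $z'=(z_1,\dots,z_{j-1})$ is a point of $\Omega_{j-1}$ over a valued field $L_{j-1}$. There is $z^*$ in the algebraic closure of $L_{j-1}$ with $(z',z^*)\in\Omega_j'$. Let $\zeta$ be a center nearest to $z^*$. Extend the derivations already constructed to $L_{j-1}(\zeta)$ by Lemma~\ref{lem:der}.

If $z^*=\zeta$, then $r_j=k$, and we take $z_j:=\zeta$ and $L_j:=L_{j-1}(\zeta)$. Otherwise let $z_j$ be an indeterminate, and give $L_j:=L_{j-1}(\zeta)(z_j)$ the Gauss norm with $|z_j-\zeta|=|z^*-\zeta|$. Then $z_j$ and $z^*$ have the same distance to every center, so $(z',z_j)\in\Omega_j'$. Extend the earlier derivations so that they kill $z_j-\zeta$; this preserves their bounds. If $r_j<k$, add $\partial_j:=p^{r_j}\,d/dz_j$, which is contracting.
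\end{proof}

\section{The local estimate}\label{sec:local}

Fix the polynomials $f_\ell$ for $\ell\ge2$, the degree $m:=\deg f_1$, and the constant term of $f_1$. List the remaining coefficients of $f_1$ as $c=(c_1,\dots,c_{m-1})$ in an \emph{admissible order}. This means that each $c_j$ is the highest or the lowest of the coefficients not yet listed. There are no such coefficients if $m\le1$. The class is now a function of $c$, and we write $w_p(c)$ for its volume.

Partition $\{1,\dots,n\}$ into \emph{parts}: one part is $\{1,\dots,m\}$, and the others are the blocks of size at least $2$. Let $n_0$ be the size of the largest part. For $I\subset\{1,\dots,m-1\}$, define
\begin{equation}\label{eq:exp}
\beta:=\frac{n-n_0}{2n},\qquad\alpha:=\max\Bigl(\frac{m-1}{n-1},\beta\Bigr),\qquad\theta_I:=\sum_{1\le j<m,\ j\notin I}\frac{j+1}{m(m-1)}.
\end{equation}
These numbers lie in $[0,1]$.

\begin{proposition}\label{pro:local}
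Let $p\mid q$. On integral vectors $c$, the function $w_p$ is $\ll$ a sum of $O((1+v_p)^A)$ functions $p^{-r_0}1_S$. For each of them there are $r_1,\dots,r_{m-1}\ge0$ such that the following hold.
\begin{enumerate}
\item For points of $S$ with given $c_1,\dots,c_{j-1}$, the coordinate $c_j$ lies in boundedly many residue classes modulo $p^{\lceil r_j\rceil}$.
\item For every $I\subset\{1,\dots,m-1\}$, we have
\[
r_0+\sum_{j\in I}r_j\gtrsim\bigl((1-\theta_I)\alpha+\theta_I\beta\bigr)v_p.
\]
\end{enumerate}
\end{proposition}

\subsection{An inequality for Vandermonde matrices}
Let $L$ be a valued field, $m\ge2$, and $t_1,\dots,t_m\in O_L^\times$. Put $\ft_m:=\{y\in L^m:\sum y_a=0\}$, and let $(e_a)$ be the standard basis of $L^m$. Regard the $c_j$ as coefficients of the monic polynomial with roots $t_a$, and put $dc_j(y):=\sum_ay_at_a\,\partial c_j/\partial t_a$. For a lattice $\fu\subset\ft_m\cap O_L^m$ and $a\neq b$, define
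\begin{equation}\label{eq:de}
\begin{aligned}
\delta_{ab}&:=\min\Bigl(\val(t_a-t_b),\ \min_{y\in\fu}\val(y_a-y_b)\Bigr),&\Sigma_\delta&:=\sum_{a<b}\delta_{ab},\\
\eta_{ab}&:=\min\{h:p^h(e_a-e_b)\in\fu\},&\Sigma_\eta&:=\sum_{a<b}\eta_{ab}.
\end{aligned}
\end{equation}
These numbers are finite and nonnegative.

\begin{lemma}\label{lem:vdm}
Let $\fu^\sharp\supset\fu$ be a lattice in $\ft_m$. Suppose that for each $j\in I$ there is $y\in\fu^\sharp$ with $dc_i(y)=0$ for $i<j$ and $\val dc_j(y)=r_j$. Then
\[
\sum_{j\in I}r_j\gtrsim\cov(\fu^\sharp)+\Sigma_\delta-\theta_I(\Sigma_\delta+\Sigma_\eta).
\]
\end{lemma}

\begin{proof}
Fix an index $a_0$. Let $\fu_0\subset\fu$ be spanned by the vectors $p^{\eta_{aa_0}}(e_a-e_{a_0})$. For $j=1,\dots,m-1$, choose $a_j\notin\{a_0,\dots,a_{j-1}\}$ to minimize
\[
\mu_j:=\eta_{a_ja_0}+\sum_{0\le i<j}\delta_{a_ja_i}.
\]
Then $\sum_j\mu_j=\cov(\fu_0)+\Sigma_\delta$.

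Let $y\in\fu_0$ satisfy $dc_i(y)=0$ for $i<j$. The logarithmic derivative of $\prod_a(x-t_a)$ in the direction $y$ is $-\sum_ay_at_a/(x-t_a)$. Expand it at $x=\infty$ and at $x=0$. As the order is admissible, $\sum_ay_at_a^i$ vanishes for $j$ consecutive integers $i$, and $dc_j(y)$ is a unit times this sum for an adjacent integer. Hence, for a suitable $l\in\Z$,
\[
\val dc_j(y)=\val\sum_ay_at_a^l\prod_{0\le i<j}(t_a-t_{a_i})\ge\mu_j.
\]
Compare $\fu_0$ and $\fu^\sharp$ along the filtration of $\ft_m$ by the common kernels of $dc_1,\dots,dc_{j-1}$. We get $\cov(\fu_0)-\cov(\fu^\sharp)\ge\sum_{j\in I}(\mu_j-r_j)$, that is,
\begin{equation}\label{eq:greedy}
\sum_{j\in I}r_j\ge\cov(\fu^\sharp)+\Sigma_\delta-\sum_{j\notin I}\mu_j.
\end{equation}

It remains to bound $\mu_j$. Let $B\ni a_0$ be any set of $j+1$ indices. Descend through the balls of the ultrametric $p^{-\delta}$, always choosing a ball which contains more points of $B$ than of $\{a_0,\dots,a_{j-1}\}$. We arrive at $a\in B\smallsetminus\{a_0,\dots,a_{j-1}\}$ with $\sum_{i<j}\delta_{aa_i}\le\sum_{b\in B\smallsetminus\{a\}}\delta_{ab}$. We claim that
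\begin{equation}\label{eq:layer}
j\mu_j\le j\Bigl(\eta_{aa_0}+\sum_{b\in B\smallsetminus\{a\}}\delta_{ab}\Bigr)\lesssim\sum_{\{b,b'\}\subset B}(\delta_{bb'}+\eta_{bb'}).
\end{equation}
The first inequality holds by the choice of $a_j$. For the second, add $\val(2)$ to every $\eta$. The definitions then give $\delta_{bb''}\le\eta_{bb'}$ for all $b',b''\ne b$. It suffices to compare, for each $h\ge0$, the numbers of terms exceeding $h$ on the two sides.

Let $C\subset B$ consist of $a$ and those $b$ with $\delta_{ab}>h$, and let $l:=|C|$. Suppose $l\ge2$. The left side counts at most $jl$ terms. Every pair in $B$ meeting $C$ has $\eta>h$, and every pair inside $C$ has $\delta>h$. So the right side counts at least $l(j+1-l)+l(l-1)=jl$ terms. Suppose $l=1$. The left side counts $j$ terms if $\eta_{aa_0}>h$, and none otherwise. In the former case the equivalence relation $\eta\le h$ has at least two classes in $B$, so at least $j$ pairs are inequivalent. This proves \eqref{eq:layer}.

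Now choose $a_0$, and then $B\ni a_0$, uniformly at random. By \eqref{eq:layer}, the mean of $\mu_j$ is $\lesssim\frac{j+1}{m(m-1)}(\Sigma_\delta+\Sigma_\eta)$. Averaging \eqref{eq:greedy} over $a_0$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{pro:local}}

\emph{Step 1: the cells.}
Let $y$ denote the free entries of $(\bar u,u)$. Let $\Omega$ be the set of $(c,y)$ with entries in $O_\K$ such that the matrix \eqref{eq:chart} lies in $\mathcal H(\K)$, for some $\sigma$ and some order of the roots of $f_1$. It is definable. Apply Proposition~\ref{pro:cells} with $k:=\lceil v_p\rceil+1$. For a cell, let $S$ be its projection to the $c$-space. Let $r_1,\dots,r_{m-1}$ be its exponents for the coordinates $c_j$, and let $r_0$ be the sum of its exponents for the coordinates $y_i$. Property~(1) is then immediate.

Fix an integral $c$. The points of $\cO\cap K_p'$ have coordinates of bounded degree, so they are covered by the cells. Outside a proper subvariety of $\cO$, the centers $\zeta_i$ for the $y_i$ are branches of algebraic functions of $y_1,\dots,y_{i-1}$ of bounded degree. They take values in one extension of $\Q_p$ of bounded degree, as $\Q_p$ has boundedly many extensions of any given degree. We have $\bigwedge d(y_i-\zeta_i)=\bigwedge dy_i$. Apply Lemma~\ref{lem:box} to the functions $y_i-\zeta_i$, on the \'etale cover on which they are defined. It shows that a cell contributes $O(p^{-r_0}1_S(c))$ to $w_p(c)$.

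It remains to prove (2). If $r_j=k$ for some $j\in I$, or if the exponent of some $y_i$ equals $k$, there is nothing to prove. We assume otherwise.

\smallskip\noindent\emph{Step 2: differentiating at the generic point.}
Take the point given by Proposition~\ref{pro:cells}(2), and adjoin the roots of $f_1$ to $L$. We obtain $g=x\,tu\,x^{-1}\in\mathcal H(L)$ with $x\in\GL_n(O_L)$. By Lemma~\ref{lem:der}, we may rescale the derivations to be contracting. This changes the exponents by amounts $\lesssim0$, which we ignore. Let $\mathcal D$ be the $O_L$-span of the derivations, and put
\[
\fh:=\Ad(x^{-1})\fh_L,\qquad F_\partial:=x^{-1}\partial x\in\bar\fn,\qquad B_\partial:=(tu)^{-1}\partial(tu)\qquad(\partial\in\mathcal D).
\]
We view $\ft_m$ as the traceless diagonal matrices supported in the first $m$ positions. The roots of the $f_\ell$ with $\ell\ge2$ and the value $f_1(0)$ are constants. So $B_\partial\in\ft_m\oplus\fn$, with diagonal part $t^{-1}\partial t$. Since $\partial$ preserves $\fh_L$, and by Lemma~\ref{lem:lie}, we have
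\begin{align}
\partial Y+[F_\partial,Y]&\in\fh\qquad\text{for all }Y\in\fh,\label{eq:d1}\\
(\Ad(tu)^{-1}-1)F_\partial+B_\partial&\in\fh.\label{eq:d2}
\end{align}

The derivations attached to the $y_i$ kill $c$, and hence $t$. Their vectors $F_\partial+B_\partial$ span a lattice in $\bar\fn\oplus\fn$ with $\cov=r_0$. In particular, $\ff:=\{F_\partial:\partial\in\mathcal D\}$ is a lattice in $\bar\fn$. Define
\[
\fl:=\{F_\partial+B_\partial:\partial\in\mathcal D\}+\fh\cap(\ft_m\oplus\fn).
\]
Let $\fu\subset\fu^\sharp$ be the projections to $\ft_m$ of $\fh\cap(\ft_m\oplus\fn)$ and of $\fl$. By \eqref{eq:d2}, $\fl\cap(\ft_m\oplus\fn)=\fh\cap(\ft_m\oplus\fn)$. Computing $\cov(\fl)$ in two ways gives
\begin{equation}\label{eq:two}
r_0+\cov(\fu^\sharp)\ge\cov(\fl)=\cov(\ff)+\cov(\fh\cap\fn)+\cov(\fu).
\end{equation}

\smallskip\noindent\emph{Step 3: initial lattices.}
Choose $\lambda'\in\R^n$ which is constant on blocks and decreases from block to block, such that distinct ordered pairs of distinct blocks give distinct differences. Let $\lambda$ be a small, generic, strictly decreasing perturbation of $\lambda'$. Give $E_{ab}$ the weight $\lambda_a-\lambda_b$. For a lattice $\mathfrak m$, let $\ini\mathfrak m$ be the span of the lowest weight components of its elements. It has the same $\cov$ as $\mathfrak m$. Write
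\[
\ini\fh=\ft'\oplus\bigoplus_{a\ne b}O_Lp^{h_{ab}}E_{ab},\qquad\ini\ff=\bigoplus_{E_{ab}\in\bar\fn}O_Lp^{\varphi_{ab}}E_{ab},
\]
where $\ft'\supset\fu$ is a lattice of traceless diagonal matrices. All the lattices here are integral, so $h_{ab}$, $\varphi_{ab}$ and $\cov(\fu)$ are nonnegative. For $a>b$ in different blocks, put $\kappa_{ab}=\kappa_{ba}:=\varphi_{ab}+h_{ba}$. The sum of the $\kappa_{ab}$ over these pairs is $\cov(\ff)+\cov(\fh\cap\fn)$.

In \eqref{eq:d1}, the term $\partial Y$ has no weight lower than those of $Y$, while $F_\partial$ has negative weights. Hence $[\ini\ff,\ini\fh]\subset\ini\fh$. For $a>b$ in different blocks and $a'\notin\{a,b\}$, this gives
\begin{gather}
h_{aa'}\le\varphi_{ab}+h_{ba'},\qquad h_{a'b}\le h_{a'a}+\varphi_{ab},\label{eq:r1}\\
p^{\kappa_{ab}}(E_{aa}-E_{bb})\in\ft',\qquad h_{ab}+h_{ba}\le2\kappa_{ab}+\val(2).\label{eq:r2}
\end{gather}

Define $\delta$ and $\eta$ from $\fu$ by \eqref{eq:de}. For $b<a\le m$ we have, more precisely,
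\begin{equation}\label{eq:r3}
\eta_{ab}\le\kappa_{ab},\qquad h_{ab}+h_{ba}\le\kappa_{ab}+\delta_{ab}.
\end{equation}
To see this, take $\partial$ such that $F_\partial$ has lowest term $p^{\varphi_{ab}}E_{ab}$. First apply \eqref{eq:d1} to $Y$ with lowest term $p^{h_{ba}}E_{ba}$. As $\{a\}$ and $\{b\}$ are blocks, all other terms of $F_\partial$ and $Y$ have strictly larger $\lambda'$-weight. So the result lies in $p^{\kappa_{ab}}(E_{aa}-E_{bb})+\fn$, which proves the first inequality. Next, the $E_{ab}$-component of \eqref{eq:d2} gives $h_{ab}\le\varphi_{ab}+\val(t_a-t_b)$. If $Y\in\fh\cap(\ft_m\oplus\fn)$ has diagonal part $y$, then the $E_{ab}$-component of \eqref{eq:d1} gives $h_{ab}\le\varphi_{ab}+\val(y_a-y_b)$. This proves the second inequality.

Define
\[
\mathsf K:=\sum_{a>b\text{ in different parts}}\kappa_{ab},\qquad\mathsf U:=\cov(\fu)+\sum_{a\ne b,\ a,b\le m}h_{ab}.
\]
Let $\Sigma:=\cov(\fu)+\sum_{b<a\le m}\kappa_{ab}$. Then \eqref{eq:r3} gives $\Sigma\ge\Sigma_\eta$ and $\Sigma+\Sigma_\delta\ge\mathsf U$. The vectors $t^{-1}\partial_jt\in\fu^\sharp$ satisfy the hypothesis of Lemma~\ref{lem:vdm}. That lemma and \eqref{eq:two} yield
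\begin{equation}\label{eq:key}
r_0+\sum_{j\in I}r_j\gtrsim\mathsf K+(1-\theta_I)(\Sigma+\Sigma_\delta)+\theta_I(\Sigma-\Sigma_\eta)\ge\mathsf K+(1-\theta_I)\mathsf U.
\end{equation}
If $m\le1$, then $\mathsf U=0$ and \eqref{eq:key} is just \eqref{eq:two}.

By Lemma~\ref{lem:lie}, we have
\[
v_p\lesssim\cov(\fh)=\cov(\ft')+\sum_{a\ne b}h_{ab}.
\]
The next two claims therefore give $\mathsf K\gtrsim\beta v_p$ and $\mathsf K+\mathsf U\gtrsim\alpha v_p$. With \eqref{eq:key}, they complete the proof.

\medskip\noindent\emph{Claim 1. If $m\ge2$, then $\cov(\fh)\le\frac{n-1}{m-1}(\mathsf K+\mathsf U)$.}

\smallskip\noindent\emph{Proof of Claim 1.}
Let $s:=n-m$ and $\mathsf K_1:=\sum_{b\le m<a}\kappa_{ab}\le\mathsf K$. For each $b\le m$, \eqref{eq:r2} and \eqref{eq:r1} give
\[
\cov(\ft')\le\cov(\fu)+\sum_{a>m}\kappa_{ab},\qquad\sum_{a\ne a',\ a,a'>m}h_{aa'}\le(s-1)\sum_{a>m}\kappa_{ab}.
\]
We average these over $b$. For $a>m\ge a'$, we average the first inequality of \eqref{eq:r1} over the $m-1$ indices $b\le m$ different from $a'$. Summing over $a$ and $a'$, we obtain
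\[
\sum_{a'\le m<a}(h_{aa'}+h_{a'a})\le\mathsf K_1+\frac s{m-1}\mathsf U.
\]
Altogether $\cov(\fh)\le(1+\frac s{m-1})\mathsf U+(1+\frac sm)\mathsf K_1$, which proves the claim.

\medskip\noindent\emph{Claim 2. If $n_0<n$, then $\cov(\fh)\lesssim\frac{2n}{n-n_0}\mathsf K$.}

\smallskip\noindent\emph{Proof of Claim 2.}
By \eqref{eq:r2}, the $h_{ab}$ with $a,b$ in different parts have sum $\lesssim2\mathsf K$.

If $a\ne a'$ lie in one part and $b$ lies outside it, then \eqref{eq:r1} gives $h_{aa'}+h_{a'a}\le\kappa_{ab}+\kappa_{a'b}$. Averaging over $b$, we find that the $h_{aa'}$ inside the parts have sum at most $\frac{2(n_0-1)}{n-n_0}\mathsf K$.

Finally, consider the graph which joins indices in different parts, with edge weights $\kappa_{ab}$. By \eqref{eq:r2}, $\cov(\ft')$ is at most the weight of a minimal spanning tree. This weight is $\int_0^\infty(l(h)-1)\,dh$, where $l(h)$ is the number of components formed by the edges of weight at most $h$. Every cut of the graph has at least $n-n_0$ edges. Indeed, two points of one part are joined by at least $n-n_0$ disjoint paths, and a cut which splits no part has at least $n-1$ edges. So if $l(h)\ge2$, at least $l(h)(n-n_0)/2$ edges have weight greater than $h$. Hence $\cov(\ft')\le\frac2{n-n_0}\mathsf K$. Adding the three bounds proves the claim. \qed

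\section{Summation over characteristic polynomials}\label{sec:sum}

In this section we prove the following stronger form of Theorem~\ref{thm:count}. Restricting $x$ to a fixed small neighborhood of the identity, and enlarging $X$ by a bounded factor, recovers that theorem.

\begin{theorem}\label{thm:integrated}
Let $\Gamma'<\Gamma$ have index $V$ and degree at most $D$. For all $X,Y\ge2$, we have
\[
\int_{\mathcal F_Y}\ \sum_{\gamma\in\Gamma,\ \Ht(x^{-1}\gamma x)\le X}\fix(\gamma)\,dx\ll(XYV)^\epsilon(X^2+VX).
\]
\end{theorem}

Let $f$ be monic of degree $l$ with $|f(0)|=1$. Let $x_1\ge\dots\ge x_l$ be the logarithms of the moduli of its complex roots, and put
\[
s_i(f):=x_1+\dots+x_i,\qquad R(f):=\sum_{i=1}^{l-1}s_i(f)=\frac12\sum_{a<b}|x_a-x_b|.
\]
The sequence $s_i(f)$ is concave and vanishes at $i=0$ and $i=l$. The coefficient of $f$ in degree $l-i$ is $O(e^{s_i(f)})$. If $f$ is the characteristic polynomial of $g\in G$, then $R(f)\le\log\Ht(g)$.

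\begin{lemma}\label{lem:sides}
Let $f$ have degree $m\ge2$. The $j$th smallest of $s_1(f),\dots,s_{m-1}(f)$ is at least $\frac{j+1}{m(m-1)}R(f)$.
\end{lemma}

\begin{proof}
Call this number $M$. The case $j=m-1$ is trivial. If $j=1$, then $M=s_1$ by concavity and symmetry, and $s_i\le iM$ gives the result.

Let $2\le j\le m-2$. By concavity, the $j$ smallest terms are the first $a$ and the last $b$, for some $a,b\geq0$ with $a+b=j$. On $[a,m-b]$ put $\psi(x):=\min(x/a,(m-x)/b)$, omitting a term with denominator $0$. Then $s_i\le M\psi(i)$ for $a<i<m-b$. The function $\psi$ is concave, is at least $1$, and has integral $(m^2-j^2)/2j$. The trapezoid rule gives
\[
R(f)\le M\Bigl(j-1+\frac{m^2-j^2}{2j}\Bigr)\le M\,\frac{m(m-1)}{j+1}.
\]
The last inequality amounts to $(j-1)m^2-2jm-j(j+1)(j-2)\ge0$. The left side increases for $m\ge j+2$, and equals $2(j-2)(j+1)$ at $m=j+2$.
\end{proof}

\begin{lemma}\label{lem:heights}
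For a class, put $R:=R(\prod_\ell f_\ell^\ell)$ and $R':=\sum_{\ell\ge2}R(f_\ell)$. With $\alpha$ and $\beta$ as in \eqref{eq:exp}, we have $R'\le\beta R$ and $R(f_1)+R'\le\alpha R$.
\end{lemma}

\begin{proof}
If $\deg f\ge2$, the triangle inequality through each root of $f'$ gives
\begin{equation}\label{eq:tri}
R(ff')\ge\frac{\deg(ff')-1}{\deg f-1}R(f)+R(f').
\end{equation}
Let $f_*:=\prod_{\ell\ge2}f_\ell^\ell$, of degree $s=n-m$. Let $n'$ be the total degree of those of its factors $f_\ell^\ell$ with $\deg f_\ell\ge2$. If $n'=0$, then $R'=0$ and \eqref{eq:tri} suffices. Assume $n'>0$. Since $R(f_\ell^\ell)=\ell^2R(f_\ell)$, \eqref{eq:tri} gives
\[
R'\le\frac{n'}{4s}R(f_*)\le\frac{n'}{4n}R,\qquad R(f_1)+R'\le\max\Bigl(\frac{m-1}{n-1},\frac{n'}{4s}\Bigr)R.
\]
No part contains more than half of the $n'$ indices in question. So $n-n_0\ge n'/2$, which proves the first bound.

For the second we show $n'/4s\le\alpha$. If $n_0\ne m$, then $n-n_0\ge m+n'/2$, so $\beta\ge\frac{m+n'/2}{2(m+s)}\ge\frac{n'}{4s}$. If $n_0=m$, then $\alpha=\max(\frac{m-1}{n-1},\frac{n-m}{2n})\ge\frac14$.
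\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integrated}]
By Proposition~\ref{pro:class}, it suffices to prove \eqref{eq:goal} for the classes with $R\le\log X$, the product being over $p\mid q$. Group these classes according to the degrees and constant terms of the $f_\ell$, and the integer parts of all the $s_i(f_\ell)$. There are $O((\log X)^A)$ groups. Fix a group and one class in it. Let $s_i$, $R_1$ and $R'$ be the values of $s_i(f_1)$, $R(f_1)$ and $\sum_{\ell\ge2}R(f_\ell)$ for this class.

Within the group there are $O(e^{R'})$ choices of $(f_\ell)_{\ell\ge2}$. Fix one. By concavity, the coefficients of $f_1$ have an admissible order in which the corresponding numbers $e^{s_i}$ are nondecreasing. Call these numbers $Z_1\le\dots\le Z_{m-1}$, so that $c_j\ll Z_j$. Lemma~\ref{lem:sides} gives
\[
\prod_{j\in I}Z_j\le e^{(1-\theta_I)R_1}\qquad\text{for every }I.
\]

For each $p\mid q$, choose one term $p^{-r_{0,p}}1_{S_p}$ of Proposition~\ref{pro:local}. There are $O(V^\epsilon)$ choices in all. We pick $c_1,c_2,\dots$ in turn and use the Chinese remainder theorem. The sum over $c$ of the product of the chosen terms is then
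\begin{align*}
&\ll V^\epsilon\prod_{p\mid q}p^{-r_{0,p}}\prod_{j=1}^{m-1}\Bigl(1+Z_j\prod_{p\mid q}p^{-r_{j,p}}\Bigr)\\
&\ll V^{2\epsilon}\sum_Ie^{(1-\theta_I)R_1}\,V^{-(1-\theta_I)\alpha-\theta_I\beta}.
\end{align*}
Here we expanded the product over $j$ and applied Proposition~\ref{pro:local}(2) at each prime. Now multiply by $e^{R'}$. Lemma~\ref{lem:heights} gives
\[
(1-\theta_I)R_1+R'=(1-\theta_I)(R_1+R')+\theta_IR'\le\bigl((1-\theta_I)\alpha+\theta_I\beta\bigr)\log X.
\]
So each $I$ contributes at most a power of $X/V$ with exponent in $[0,1]$, and this is at most $1+X/V$. After renaming $\epsilon$, we obtain \eqref{eq:goal}.
\end{proof}

\section{Density theorems}\label{sec:spectral}

We now pass from counting to multiplicities by the method of \cite{SX,GK}, using the uniformity in $Y$ to handle the cusp. Let $\mathsf R$ denote the right regular representation on $L^2(\Gamma'\backslash G)$. Let $\nabla$ be the gradient for a left-invariant metric on $G$, and $\rho$ the half sum of the positive roots. For dominant $H$ we have $\Ht(\exp H)=e^{\rho(H)}$.

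\begin{proposition}\label{pro:bessel}
Let $\Gamma'$ have index $V$ and degree at most $D$. Let $h$ be a bounded function supported in $\{\Ht^2\ll V\}$ whose left $\SO(n)$-translates involve only a fixed finite set of types. Let $T\ge1$. Let $(\phi_i)$ be orthonormal cusp forms on $\Gamma'\backslash G$ such that $\psi_i:=\mathsf R(h)\phi_i$ satisfies $\|\nabla\psi_i\|_2\le T\|\psi_i\|_2$. Then
\[
\sum_i\|\psi_i\|_2^2\ll(TV)^\epsilon\,V\,\|h\|_2^2.
\]
\end{proposition}

\begin{proof}
We first show that for some $Y\ll(qT)^A$, at least half of the mass of each $\psi_i$ lies above $\mathcal F_Y$. This is trivial if $\Gamma$ is cocompact. Otherwise, lift $\psi_i$ to $\Gamma(q)\backslash G$, which is covered with bounded multiplicity by translates of a Siegel set. Away from $\mathcal F_Y$, some simple root is $\gg Y^{1/A}$ on the diagonal Siegel coordinate. The region where this happens for a given root is fibered by closed orbits of the corresponding abelian unipotent radical. These orbits are tori whose sides have length $O(qY^{-1/A})$, and $\psi_i$ has mean zero on each of them. By the Poincar\'e inequality, the mass of the region is $O(q^2Y^{-2/A}\|\nabla\psi_i\|_2^2)$. The assertion follows.

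Put $\Theta(g):=\int_Gh(gy)\overline{h(y)}\,dy$. Bessel's inequality for the kernel of $\mathsf R(h)$ gives
\[
\sum_i|\psi_i(x)|^2\le\sum_{\gamma\in\Gamma'}\Theta(x^{-1}\gamma x).
\]
The function $\Theta$ is supported in $\{\Ht\ll V\}$. It is a matrix coefficient of the regular representation of $G$. So \cite{CHH} and Harish-Chandra's estimate for his function $\Xi$ give $|\Theta|\ll\|h\|_2^2\,\Ht^{-1+\epsilon}$. Integrate over the part of $\Gamma'\backslash G$ above $\mathcal F_Y$. The right side becomes $\int_{\mathcal F_Y}\sum_{\gamma\in\Gamma}\fix(\gamma)\Theta(x^{-1}\gamma x)\,dx$. Theorem~\ref{thm:integrated}, applied to dyadic $X\ll V$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We prove (1), letting constants depend on $\pi$. Let $\xi$ be an $\SO(n)$-finite unit vector, and put $\Phi(g):=\langle\pi(g)\xi,\xi\rangle$. Let $h$ be the restriction of $\overline\Phi$ to $\{\Ht^2\le2V\}$. Then $\|\pi(h)\xi\|\ge\|h\|_2^2$, and $\pi(h)\xi$ lies in a fixed finite-dimensional space of smooth vectors. We apply Proposition~\ref{pro:bessel} to the images of $\xi$ in orthogonal copies of $\pi$, and get
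\[
m(\pi,\Gamma')\ll V^{1+\epsilon}\|h\|_2^{-2}.
\]
This suffices if $\pp(\pi)=2$.

Otherwise let $2<\pp<\pp(\pi)$. In the open Weyl chamber, $\Phi(k_1\exp(H)k_2)$ has a convergent expansion in terms $e^{(\nu-\rho)(H)}$ times polynomials in $H$. The criterion for $L^\pp$-integrability in terms of the exponents \cite[Theorems 8.32 and 8.48]{Kna} gives an exponent $\nu$ and a regular dominant $H$ with $\operatorname{Re}\nu(H)>(1-2/\pp)\rho(H)$. Along the ray through $H$, finitely many terms dominate the expansion, and they are linearly independent on every unit ball. Integrating over a unit ball around $sH$, where $e^{2s\rho(H)}\asymp V$, gives $\|h\|_2^2\gg V^{1-2/\pp}$. Letting $\pp$ tend to $\pp(\pi)$ proves (1).

We prove (2). Let $h_0$ be a nonnegative bi-$\SO(n)$-invariant bump function of integral $1$, supported within distance $\asymp T^{-1}$ of $\SO(n)$. We can arrange that $\|h_0\|_2\ll T^A$ and that its spherical transform satisfies $|\widehat h_0(\lambda)|\ge1/2$ for $\|\lambda\|\le T$. For a fundamental coweight $H$ and an integer $j\ge1$, define $h_j$ by
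\[
\widehat h_j(\lambda):=\widehat h_0(\lambda)\sum_{w\in S_n}e^{j(w\lambda)(H)}.
\]
By the Plancherel theorem, $\|h_j\|_2\ll T^A$. By the spherical Paley--Wiener theorem for Weyl-invariant convex sets \cite{Ank}, $h_j$ is supported in $\{\Ht\ll e^{j\rho(H)}\}$. Choose an integer $J\geq1$ with $e^{2J\rho(H)}\asymp V$.

If $\pp(\pi)\ge\pp$, Harish-Chandra's bound for spherical functions gives a fundamental coweight $H$ with $\max_w\operatorname{Re}(w\lambda_\pi)(H)\ge(1-2/\pp)\rho(H)$. Tur\'an's second main theorem \cite{Tur} states that
\[
\max_{J<j\le J+N}|z_1^j+\dots+z_N^j|\gg_NJ^{-N}\qquad\text{whenever }\max_i|z_i|=1.
\]
Hence $|\widehat h_j(\lambda_\pi)|^2\gg V^{1-2/\pp-\epsilon}$ for some $j$ with $J<j\le J+n!$. There are boundedly many pairs $(H,j)$. Applying Proposition~\ref{pro:bessel} to each $h_j$ and the spherical vectors proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
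Write $q=\prod p^{k_p}$. Fix a large integer $k_0$, and put $q_1:=\prod_{p\mid q}p^{l_p}$ with $l_p:=\lceil k_p/k_0\rceil$. Then $q_1\le q^{1/k_0}\rad(q)$. At the primes dividing $q$, the closure of $\Gamma'\cap\Gamma(q_1)$ is pronilpotent. So it is a product of pro-$p$ groups $K_p''$, each lying between the principal congruence subgroups of levels $p^{k_p}$ and $p^{l_p}$.

If $p>k_0$, the quotient of these two principal congruence subgroups has nilpotency class less than $p$. By the Lazard correspondence, $\log K_p''$ is then a $\Z_p$-lattice. If $p\le k_0$, we replace $K_p''$ by a uniform subgroup of index $O_{k_0}(1)$, whose logarithm is again a lattice \cite[Chapters 3 and 4]{DDMS}. Its level divides $p^{k_p+O_{k_0}(1)}$.

In either case, membership in $K_p''$ is decided by a principal congruence condition and by linear congruences on the first $O_{k_0}(1)$ terms of the logarithmic series. So $\Gamma'$ contains a subgroup of degree $O_{k_0}(1)$ whose index in $\Gamma$ is $O_{k_0}(Vq_1^{n^2-1})$. Multiplicities can only increase on passing to a subgroup. Since $q\ll V^A$, the corollary follows from Theorem~\ref{thm:density} once $k_0$ is large in terms of $\epsilon$.
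\end{proof}

\end{document}
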